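\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Arnold diffusion in analytic a priori stable systems with a single small parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold's model of diffusion consists of a pendulum of strength $\eps$ coupled to
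rotators by a term of size $\eps\mu$. His proof needs $\mu$ to be exponentially
small in $\eps$, and it is a long-standing problem to reach the case where $\mu$
is a power of $\eps$.

We prove diffusion in this case, in any number of degrees of freedom, for an
explicit class of analytic couplings with positive Fourier coefficients. We also
give a fixed analytic perturbation of a convex integrable system, with two and a
half degrees of freedom, for which the actions drift by an amount of order one
for every small $\eps$. The proof shows that the Melnikov potential predicts the
determinant of the exponentially small splitting of the whiskers for every
frequency vector, with no arithmetic condition.
\end{abstract}

\maketitle

\section{Introduction}

Arnold's model of diffusion \cite{Arn64} describes a pendulum weakly coupled to
several rotators. In the variables $(q,p)\in\T\times\R$ and
$(\theta,I)\in\T^d\times\R^d$, where $\T=\R/2\pi\Z$ and $d\ge2$, its Hamiltonian is
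\begin{equation}\label{eq:A}
H=\frac{p^2}{2}+h(I)+\eps(\cos q-1)+\eps\mu\,(1-\cos q)f(\theta),
\end{equation}
with
\[
h(I)=\tfrac12|I|^2\qquad\text{or}\qquad h(I)=\tfrac12\left(I_1^2+\dots+I_{d-1}^2\right)+I_d .
\]
For the second choice $\theta_d$ is the time, and the system is periodically
forced. All the tori $\cT_I=\{q=p=0\}\times\T^d\times\{I\}$ are invariant. Arnold
took the second $h$, $d=2$ and, up to a translation and a sign,
$f=\cos\theta_1+\cos\theta_2$. He showed that for each $\eps>0$ and all small
enough $\mu\ne0$ there are orbits which follow a chain of these tori, so that
$I_1$ changes by an amount of order one.

The frequencies of the tori are $\eps^{-1/2}$ times faster than the pendulum.
Hence the first order term in $\mu$ of the splitting of their whiskers is of size
$\mu e^{-c/\sqrt\eps}$, and it dominates the plain error $O(\mu^2)$ only if $\mu$
is exponentially small. To obtain diffusion when $\mu$ is a power of $\eps$, so
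that there is a single small parameter, is a well known problem; see
\cite{Loc99,LMS03,SV01}.

Much is known about the splitting for one torus with several fast frequencies.
Sauzin \cite{Sau01} obtained exponentially small upper bounds for \eqref{eq:A}.
Lower bounds with $\mu$ a power of $\eps$, for couplings containing all harmonics,
were proved in \cite{DGJS97,Sau01,LMS03,DG04,DGG16}. These are the results closest
to ours. They identify the dominant harmonics of the Melnikov potential by means
of the arithmetic of the frequency, which is taken golden, quadratic or of
constant type. Such frequencies form a totally disconnected null set, whereas a
transition chain needs transversality along a whole path of frequencies.
Diffusion with polynomial parameters is known in systems with three time scales,
where only one frequency is fast \cite{GGM00,BB02}. The analytic examples of
\cite{Bes96,LM05,Zha11} contain an exponentially small term, as Arnold's does. The
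genericity theorems of \cite{BKZ16,KZ20} concern finitely differentiable
perturbations, and that of \cite{CL22} concerns a priori unstable systems.

We consider couplings $f=\sum_{k\in\Z^d}f_ke^{ik\cdot\theta}$ with real
coefficients such that, for some $\rho>0$ and $C_f\ge1$,
\begin{equation}\label{eq:f}
f_{-k}=f_k,\qquad C_f^{-1}e^{-\rho|k|}\le f_k\le C_fe^{-\rho|k|}\qquad(k\neq0),
\end{equation}
where $|k|=|k_1|+\dots+|k_d|$. An example is
$f=\prod_j(\cosh\rho-\cos\theta_j)^{-1}$. Throughout the paper $\cS$ is a bounded,
connected, relatively open subset of a level set of $h$ on which $\nabla h\ne0$,
and $m$ is an integer with
\[
2m>\ell:=(d+3)(d+4).
\]
Our first main result is the following.

\begin{thm}\label{thm:A}
Let $f$ satisfy \eqref{eq:f}. There exists $\eps_0>0$ such that, for all
$0<\eps\le\eps_0$ and all $0<|\mu|\le\eps^m$, the system \eqref{eq:A} has a
solution whose $\omega$-limit set contains $\cT_I$ for every $I\in\cS$.
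\end{thm}

Thus the actions of one orbit return infinitely often to every open subset of
$\cS$, which does not depend on $\eps$. The same proof applies to a perturbation
which contains no parameter at all.

\begin{thm}\label{thm:B}
Let $f$ satisfy \eqref{eq:f}. There exists $\eps_0>0$ such that, for all
$0<\eps\le\eps_0$, the system
\begin{equation}\label{eq:B}
H=\frac{p^2}{2}+h(I)+\eps\left(\cos q-1+\frac{p^{2m}f(\theta)}{3+\cos q}\right)
\end{equation}
has a solution whose $\omega$-limit set contains $\cT_I$ for every $I\in\cS$.
\end{thm}

For instance, given $R>0$, for every small $\eps>0$ the Hamiltonian
\[
\frac{p^2+I^2}{2}+\eps\left(\cos q-1+\frac{p^{32}}{(3+\cos q)(2-\cos\varphi)(2-\cos t)}\right)
\]
has a solution for which $I(t)$ accumulates at every point of $[-R,R]$. With one
more degree of freedom, a fixed perturbation can be obtained from Arnold's theorem
by turning $\mu$ into a conserved action. In the lowest dimension where diffusion
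is possible, we know of no earlier fixed analytic perturbation of a convex
integrable system with a drift of order one for all small $\eps$.

\begin{rem}
Arnold's trigonometric polynomial does not satisfy \eqref{eq:f}, and that case
remains open. It does satisfy \eqref{eq:f} after adding
$\eta\prod_j(\cosh\rho-\cos\theta_j)^{-1}$, for any $\eta,\rho>0$. We do not
estimate the diffusion time, and the exponent $\ell$ is not optimal.
\end{rem}

The proof has two ingredients. The first is the method used by Guardia, Paradela,
Seara and Vidal \cite{GPSV} in the restricted isosceles three body problem, which
goes back to Lazutkin. One continues the homoclinic problem in complex time until
the distance to the singularities is of the order of the fast period. There the
splitting is a bounded function which is constant along the fast flow, and this
makes its Fourier coefficients exponentially small. We apply the method to a
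Lyapunov--Schmidt reduction, in the spirit of Berti and Bolle \cite{BB02}. As in
\cite{Sau01}, no small divisors appear.

The second ingredient removes the arithmetic. We never identify the dominant
harmonics. Instead we expand the determinant of the splitting matrix at the
symmetric homoclinic orbit over all $d$-tuples of harmonics. Linearly dependent
tuples contribute exactly zero, errors included, and every other tuple has a
positive main term. Conditions on the phases of $f_k$ were used before, for
particular frequencies, in \cite{DG04}.

Section \ref{sec:descr} states the splitting theorem and deduces Theorems
\ref{thm:A} and \ref{thm:B} from it. In Section \ref{sec:red} we describe the
homoclinic orbits as zeros of a splitting function. This function is constructed
in a complex domain in Section \ref{sec:complex} and compared with the Melnikov
potential in Section \ref{sec:diff}. The Melnikov potential is computed in Section
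\ref{sec:mel}.

\section{Description of the proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:descr}

After the scaling $p=\sqrt\eps\,y$, $I=\sqrt\eps\,J$, $s=\sqrt\eps\,t$, both
systems take the form
\begin{equation}\label{eq:sys}
\dot q=y+\mu f\,\partial_yg,\qquad \dot y=\sin q-\mu f\,\partial_qg,\qquad
\dot\theta=\nu(J),\qquad \dot J=-\mu g\,\nabla f .
\end{equation}
Here $\nu(J)=\eps^{-1/2}\nabla h(\sqrt\eps J)$ is affine, with linear part $A=D^2h$
of norm one. The function $g$, and a number $a$ to be used later, are
\begin{align*}
\text{(A)}\qquad& g=1-\cos q, && a=\pi/2, &&\text{for \eqref{eq:A}},\\
\text{(B)}\qquad& g=\frac{y^{2m}}{3+\cos q}, && a=\pi/4, &&\text{for \eqref{eq:B}, with }\mu=\eps^m .
\end{align*}
From now on we label the tori by $J$.

Since $g$ vanishes to second order at $q=y=0$, the cylinder $\Lambda=\{q=y=0\}$ is
invariant. Its normal rates are $\pm1+O(\mu)$, and the derivative of the flow on
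it grows at most linearly. So, for $|\mu|$ smaller than a constant depending only
on $f$ and $g$, it is normally hyperbolic of every order. To make it compact, one
replaces $\nu(J)$ by a periodic function outside a large ball.

We use the following standard consequences \cite{Fen77,HPS77}. The manifolds
$\cW^{s,u}(\Lambda)$ are $C^2$ hypersurfaces. They are $C^2$ fibred by curves, each
formed by the points whose orbits converge exponentially, in the future or in the
past, to the orbit of one point of $\Lambda$. The fibres over $\cT_J$ form the
whiskers $\cW^{s,u}(\cT_J)$. These have dimension $d+1$, and their compact pieces
depend continuously on $J$ in the $C^1$ topology. A solution
$(v_q,v_y,v_\theta,v_J)$ of the variational equation which is tangent to
$\cW^s(\cT_J)$ satisfies
\begin{equation}\label{eq:tangent}
|v_q|+|v_y|+|v_J|=O(e^{-|s|/2}),\qquad v_\theta=O(1)
\end{equation}
as $s\to+\infty$. The same holds for $\cW^u(\cT_J)$ as $s\to-\infty$.

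The main step of the paper is the next theorem. We write
$\langle\nu\rangle=1+|\nu|$.

\begin{thm}\label{thm:split}
There exists $\mu_0>0$, depending only on $d$, $f$ and $g$, with the following
property. If $\nu=\nu(J)\neq0$ and
\begin{equation}\label{eq:small}
0<|\mu|\le\mu_0\langle\nu\rangle^{-\ell},
\end{equation}
then $\cW^u(\cT_J)$ and $\cW^s(\cT_J)$ intersect along a homoclinic orbit,
transversally within their energy level.
\end{thm}

No condition is imposed on the direction of $\nu$, which may be Diophantine,
Liouville or resonant.

\subsection{Transition chains and diffusing orbits}

We call $J$ nonresonant if the components of $\nu(J)$ are rationally independent.
For both choices of $h$ these points are dense in $\cS$. The following lemma is
Arnold's obstruction property (see \cite{FM00} for general versions). We include a
short proof.

\begin{lem}\label{lem:obstr}
Let $J$ be nonresonant, and let $\gamma$ be a $C^1$ curve which crosses
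$\cW^s(\Lambda)$ transversally at a point $\gamma(0)\in\cW^s(\cT_J)$. Then
$\cW^u(\cT_J)$ is contained in the closure of the union of the forward orbits of
the points of $\gamma$. The statement obtained by reversing time also holds.
\end{lem}

\begin{proof}
Put $x_\pm=y\pm q$. Near $\Lambda$ the stable and unstable manifolds of $\Lambda$
are graphs $x_+=\phi^s(x_-,\theta,J)$ and $x_-=\phi^u(x_+,\theta,J)$, with slopes
$O(\mu)$ on $\Lambda$. We use $X_+=x_+-\phi^s$ and $X_-=x_--\phi^u$ as coordinates.
By invariance $\dot X_\pm$ vanishes where $X_\pm$ does. Hence, in a box
$|X_\pm|\le r$ with $r$ small,
\[
\dot X_\pm=\pm\lambda_\pm X_\pm,\qquad \tfrac12\le\lambda_\pm\le2,\qquad \dot J=O(|X|^2).
\]
Moving $\gamma$ by the flow, we may assume that $\gamma(0)$ is interior to the box.
For small $\tau\neq0$, $|X_+(\gamma(\tau))|$ is comparable to $|\tau|$. So the orbit
of $\gamma(\tau)$ leaves the box through $X_+=\pm r$ at a time $T(\tau)$ which is
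continuous in $\tau$ and comparable to $\log(1/|\tau|)$. Both signs occur, one on
each side of $\tau=0$. During the passage, $|X|\le r(e^{-s/2}+e^{-(T-s)/2})$.

Let the orbit of $\gamma(0)$ be asymptotic to $(\theta_++\nu s,J)$. By Gronwall's
inequality there is $\kappa>0$ such that the orbits of $\gamma(\tau)$ and
$\gamma(0)$ are $|\tau|^{1/2}$-close up to the time
$T_1=\kappa\log(1/|\tau|)\le T/2$. Integrating $\dot J$ and then $\dot\theta$ from
$T_1$, we find $\kappa'>0$ such that, for $T_1\le s\le T$,
\begin{equation}\label{eq:passage}
|J(s)-J|+|\theta(s)-\theta_+-\nu s|=O\big(T|\tau|^{\kappa'}+e^{-(T-s)}\big).
\end{equation}

Fix $\theta_*\in\T^d$ and a side of $\tau=0$. Since $J$ is nonresonant and $T$ takes
all large values, there are $\tau_j\to0$ on that side with
$\theta_++\nu T(\tau_j)\to\theta_*$. Let $b$ be a limit of the exit points. Then
$X_-(b)=0$ and, by \eqref{eq:passage}, the backward orbit of $b$ converges to that
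of $(\theta_*,J)$. So $b$ is the point where the unstable fibre of $(\theta_*,J)$
meets $X_+=\pm r$. The whole orbit of $b$ lies in the closure under consideration,
and these orbits fill $\cW^u(\cT_J)\setminus\cT_J$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
On $\cS$ we have $|\nu|=O(\eps^{-1/2})$. As $2m>\ell$, condition \eqref{eq:small}
holds on all of $\cS$ when $\eps$ is small. Transversal intersections persist, so
by Theorem \ref{thm:split} each point of $\cS$ has a neighbourhood $U\subset\cS$
with this property: for $J',J''\in U$, the whiskers $\cW^u(\cT_{J'})$ and
$\cW^s(\cT_{J''})$ have an intersection point which is transversal within the
energy level.

On $\cW^u(\Lambda)$ the energy equals that of the base point, so its differential
does not vanish there. Therefore the hypersurface $\cW^u(\Lambda)$ is not tangent
to the energy level. It follows that $\cW^s(\cT_{J''})$ contains a curve which
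crosses $\cW^u(\Lambda)$ transversally at a point of $\cW^u(\cT_{J'})$. If $J'$ is
nonresonant, the reversed form of Lemma \ref{lem:obstr} gives
\[
\cW^s(\cT_{J'})\subset\overline{\cW^s(\cT_{J''})}.
\]
Since $\cS$ is connected and the nonresonant points are dense, the closed set
$\mathcal X=\overline{\cW^s(\cT_J)}$ is the same for all nonresonant $J\in\cS$.

Let $V$ be an open set meeting $\bigcup_{J\in\cS}\cT_J$, and let $j\in\mathbb N$.
Then $V$ meets a nonresonant torus $\cT_J$ with $J\in\cS$. The points of
$\mathcal X$ whose orbit lies in $V$ at some time larger than $j$ form an open
subset of $\mathcal X$. This subset contains $\cW^s(\cT_J)$, so it is dense. Let
$V$ run through a countable basis and $j$ through $\mathbb N$. By Baire's theorem
some point belongs to all these subsets, and its orbit has the required
$\omega$-limit set.
\end{proof}

\section{The homoclinic orbits as zeros of a splitting function}\label{sec:red}

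In the rest of the paper $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CY$, with $C$
depending only on $d$, $f$ and $g$. In particular, $C$ depends neither on $\nu$ nor
on $\mu$.

\subsection{The unperturbed homoclinic solution}

The separatrix of the pendulum is $x_h=(q_h,y_h)=(4\arctan e^s,\,2\sech s)$. It is
holomorphic for $|\Im s|<\pi/2$, and
\begin{equation}\label{eq:hom}
\cos q_h=1-2\sech^2s,\qquad \sin q_h=-2\sech s\tanh s,\qquad
3+\cos q_h=\frac{2\cosh2s}{\cosh^2s}.
\end{equation}
Thus the singularities of $g(x_h(s))$ closest to the real axis are $s=\pm ia$.

The variational equation of the pendulum is $\dot z=Bz$, with
$B=\left(\begin{smallmatrix}0&1\\ \cos q_h&0\end{smallmatrix}\right)$. It has the
solutions
\[
\zeta_1=(y_h,\dot y_h),\qquad \zeta_2=(\chi,\dot\chi),\qquad
\chi=\tfrac14(\sinh s+s\sech s).
\]
They satisfy $\zeta_1\wedge\zeta_2=1$, where $b\wedge b'=b_1b_2'-b_2b_1'$.

\subsection{The perturbed problem and the Melnikov potential}

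Fix a torus $\cT_J$ and let $\nu=\nu(J)$. We look for solutions of \eqref{eq:sys}
of the form $(x_h(s)+z,\ \theta+u,\ J+P)$. The unknown $\xi=(z,u,P)$ is a function
of $(s,\theta)$, to be evaluated along a characteristic of
\[
\cL=\partial_s+\nu\cdot\partial_\theta .
\]
The nonlinear terms of the resulting equations are $F=(F_z,F_P)$, where
\begin{align*}
F_z(\xi)&=\big(0,\ \sin(q_h+z_1)-\sin q_h-z_1\cos q_h\big)
 +\mu f(\theta+u)\,(\partial_yg,-\partial_qg)(x_h+z),\\
F_P(\xi)&=-\mu\,g(x_h+z)\,\nabla f(\theta+u).
\end{align*}
In order to solve the problem on every characteristic, we add multipliers
$C_0\in\mathbb C$ and $C\in\mathbb C^d$ with $\cL C_0=0$ and $\cL C=0$. Put
$\psi(s)=\pi^{-1/2}e^{-s^2}$ and $e_2=(0,1)$. We consider the system
\begin{equation}\label{eq:red}
\cL z=Bz+F_z(\xi)-C_0\psi e_2,\qquad \cL P=F_P(\xi)-C\psi,\qquad \cL u=AP .
\end{equation}
We ask that $z$ and $P$ decay at both ends, and that on each characteristic
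\begin{equation}\label{eq:norm}
\int\psi\;z\wedge\zeta_2\,ds=0,\qquad \int\psi\,u\,ds=0 .
\end{equation}
We call $c(\theta)=C(0,\theta)$ the \emph{splitting function}, and we set
$c_0(\theta)=C_0(0,\theta)$. If both vanish at a real point $\theta_0$, the
characteristic $(s,\theta_0+\nu s)$ gives an orbit homoclinic to $\cT_J$.

To first order in $\mu$, the splitting function is $-\mu\nabla M$, where $M$ is the
Melnikov potential
\begin{equation}\label{eq:M}
M(\theta)=\int_\R g(x_h(s))f(\theta+\nu s)\,ds=\sum_{k\in\Z^d}M_ke^{ik\cdot\theta}.
\end{equation}
We put
\[
\cM=-D^2M(0)=\sum_kM_k\,kk^T,\qquad N(k)=\rho|k|+a|k\cdot\nu| .
\]
Let $N_*$ be the minimum of $N(k^1)+\dots+N(k^d)$ over all linearly independent
$k^1,\dots,k^d\in\Z^d$. Taking the canonical basis, we see that
$N_*\lesssim\langle\nu\rangle$. The next proposition is proved in Section
\ref{sec:mel}.

\begin{prop}\label{prop:mel}
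For every $\nu\in\R^d$ we have $M_k\gtrsim e^{-N(k)}$ for all $k\ne0$, and
$\det\cM\gtrsim e^{-N_*}$.
\end{prop}

\begin{thm}\label{thm:det}
Assume \eqref{eq:small}, with $\mu_0$ small enough. Then
\eqref{eq:red}--\eqref{eq:norm} has a real analytic solution such that:
\begin{itemize}
\item[(i)] $c(0)=0$ and $c_0(0)=0$;
\item[(ii)] $\det Dc(0)=\mu^d\det\cM\,\big(1+O(|\mu|\langle\nu\rangle^{\ell})\big)$;
\item[(iii)] if $Dc(0)$ is invertible, the tangent spaces to $\cW^u(\cT_J)$ and
$\cW^s(\cT_J)$ along the homoclinic orbit given by \textup{(i)} have only the
direction of the flow in common.
\end{itemize}
\end{thm}

The whiskers have dimension $d+1$ and the energy level has dimension $2d+1$. Hence
Theorem \ref{thm:split} follows from Proposition \ref{prop:mel} and Theorem
\ref{thm:det}. The proof of Theorem \ref{thm:det} occupies the next two sections.

\section{The homoclinic problem in complex domains}\label{sec:complex}

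Let $\delta=\delta_0/\langle\nu\rangle$, where $\delta_0>0$ is a small constant
depending only on $\rho$. Once $\delta_0$ is fixed, \eqref{eq:small} says that
$|\mu|\delta^{-\ell}$ is as small as we please. We work in the domain
\[
D=\{|\Im s|<a-\delta\}\times\{\theta\in(\mathbb C/2\pi\Z)^d:\ |\Im\theta_j|<\rho-2\delta\},
\]
which comes within one fast period of the singularities. It is a union of
characteristics $\{(s+x,\theta+\nu x):x\in\R\}$.

Put $w=e^{-|\Re s|/2}$. For unknowns $\xi$, and for right hand sides
$\Gamma=(\Gamma_z,\Gamma_P)$, we use the norms
\[
\|\xi\|=\sup\big(w^{-1}|z|+|u|+w^{-1}|P|\big),\qquad \|\Gamma\|=\sup w^{-1}|\Gamma| .
\]
They will be applied both to holomorphic functions on $D$ and to continuous
functions on a single characteristic. The next two lemmas hold in either setting.

\subsection{Estimates for the nonlinear terms}

\begin{lem}\label{lem:F}
The map $F$ is holomorphic on the ball $\|\xi\|<\delta^2$, and there
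\[
\|F(0)\|+\|DF_P(\xi)\|\lesssim|\mu|\delta^{-d-5},\qquad
\|DF_z(\xi)\|\lesssim|\mu|\delta^{-d-5}+\delta^{-2}\|\xi\| .
\]
\end{lem}

\begin{proof}
We have $|\Im(\theta+u)_j|\le\rho-\delta$. By \eqref{eq:f}, the function $f$ and its
derivatives of order at most two are $O(\delta^{-d-2})$ at $\theta+u$.

By \eqref{eq:hom}, $\sin(q_h+z_1)$ and $\cos(q_h+z_1)$ are $O(\delta^{-2})$. In case
(B) we have more: $x_h$ is bounded on $D$, and $|3+\cos q_h|\gtrsim\delta$. Since
$|z|\le\delta^2$, this gives $|3+\cos(q_h+z_1)|\gtrsim\delta$. So in both cases the
derivatives of $g$ of order at most two are $O(\delta^{-3})$ at $x_h+z$.

For $|\Re s|\ge1$, the point $x_h+z$ is at distance $O(w)$ from the saddle, where
$g$ vanishes to second order. Hence
\begin{equation}\label{eq:g}
|D^jg(x_h+z)|\lesssim\delta^{-3}w^{2-j},\qquad j=0,1,2 .
\end{equation}
These bounds control all the terms containing $\mu$. The derivative of the
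remaining term of $F_z$ is $\cos(q_h+z_1)-\cos q_h=O(\delta^{-2}|z|)$.
\end{proof}

\subsection{The inverse operator}

\begin{lem}\label{lem:G}
Let $\|\Gamma\|<\infty$. There is a unique triple $(\xi,C_0,C)$, with
$\|\xi\|<\infty$ and $C_0,C$ constant on characteristics, which satisfies
\eqref{eq:norm} and
\begin{equation}\label{eq:lin}
\cL z=Bz+\Gamma_z-C_0\psi e_2,\qquad \cL P=\Gamma_P-C\psi,\qquad \cL u=AP .
\end{equation}
The multiplier $C$ is the integral of $\Gamma_P$ along the characteristic. The
linear operator $\cG:\Gamma\mapsto\xi$ has norm $O(\delta^{-6})$.
\end{lem}

\begin{proof}
Fix a characteristic and parametrize it by $s$, which runs over a horizontal line.
By Cauchy's theorem, $\int\psi=1$ and $\varkappa=\int y_h\psi>0$ do not depend on
the line. Moreover,
\[
|\psi|\lesssim e^{-(\Re s)^2},\qquad |\zeta_1|\lesssim\delta^{-2}w^2,\qquad
|\zeta_2|\lesssim\delta^{-2}w^{-2}.
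\]
For a function $\Phi$ on the line, let
\[
\mathcal J\Phi(s)=\int\psi(\sigma)\int_\sigma^s\Phi(\sigma')\,d\sigma'\,d\sigma .
\]
This is the only primitive of $\Phi$ with $\int\psi\,\mathcal J\Phi=0$.

Since $P$ must vanish at both ends, necessarily
\[
C=\int\Gamma_P,\qquad P=\int_{-\infty}^s(\Gamma_P-C\psi)=-\int_s^{+\infty}(\Gamma_P-C\psi),
\qquad u=\mathcal J(AP).
\]
Hence $|P|\lesssim w\|\Gamma\|$ and $|u|\lesssim\|\Gamma\|$.

Now write $z=\alpha\zeta_1+\beta\zeta_2$ and $\tilde\Gamma=\Gamma_z-C_0\psi e_2$. The
first equation in \eqref{eq:lin} becomes $\dot\alpha=\tilde\Gamma\wedge\zeta_2$,
$\dot\beta=\zeta_1\wedge\tilde\Gamma$. The function $\beta=\zeta_1\wedge z$ must
vanish at both ends, and $\alpha=z\wedge\zeta_2$ must satisfy \eqref{eq:norm}. As
$\zeta_1\wedge e_2=y_h$, necessarily
\[
C_0=\frac1\varkappa\int\zeta_1\wedge\Gamma_z,\qquad
\beta=\int_{-\infty}^s\zeta_1\wedge\tilde\Gamma=-\int_s^{+\infty}\zeta_1\wedge\tilde\Gamma,
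\qquad \alpha=\mathcal J(\tilde\Gamma\wedge\zeta_2).
\]
We obtain in turn
\[
\|\tilde\Gamma\|\lesssim\delta^{-2}\|\Gamma\|,\qquad
|\beta|\lesssim\delta^{-4}w^3\|\Gamma\|,\qquad
|\alpha|\lesssim\delta^{-4}w^{-1}\|\Gamma\|,\qquad
|z|\lesssim\delta^{-6}w\|\Gamma\| .
\]

Finally, the value of each of these expressions at $(s,\theta)$ is a locally
uniformly convergent integral, over real $x$, of functions evaluated at
$(s+x,\theta+\nu x)$. So they are holomorphic on $D$ whenever $\Gamma$ is.
\end{proof}

\subsection{Solution of the fixed point equation}

\begin{thm}\label{thm:fix}
Assume \eqref{eq:small}. The problem \eqref{eq:red}--\eqref{eq:norm} has a solution
which is holomorphic on $D$, real for real $(s,\theta)$, and satisfies
\begin{equation}\label{eq:xi}
\|\xi\|\lesssim|\mu|\delta^{-d-11},\qquad \|\cG\,DF(\xi)\|\le\tfrac12 .
\end{equation}
The functions $c$ and $c_0$ are odd.
\end{thm}

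\begin{proof}
By Lemma \ref{lem:G}, the problem is equivalent to $\xi=\cG F(\xi)$. By Lemmas
\ref{lem:F} and \ref{lem:G}, $\|\cG F(0)\|\le K|\mu|\delta^{-d-11}$ for some constant
$K$. On the ball of radius $2K|\mu|\delta^{-d-11}<\delta^2$ we have
\[
\|\cG\,DF(\xi)\|\lesssim\delta^{-6}\big(|\mu|\delta^{-d-5}+|\mu|\delta^{-d-13}\big)
\lesssim|\mu|\delta^{-d-19}.
\]
This is at most $1/2$ for small $\mu_0$, because $\ell\ge d+19$. So there is a unique
fixed point in the ball. By uniqueness it is real for real arguments.

We have $q_h(-s)=2\pi-q_h(s)$. The functions $y_h$, $\psi$ and $f$ are even, $\chi$
is odd, and $g$ is even in $q$. Therefore $(-z_1,z_2,-u,P)(-s,-\theta)$ also solves
\eqref{eq:red}--\eqref{eq:norm}, with multipliers $-(C_0,C)(-s,-\theta)$. It has the
same norm as $\xi$, so the two solutions coincide. Setting $s=0$ shows that $c$ and
$c_0$ are odd.
\end{proof}

This proves item (i) of Theorem \ref{thm:det}.

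\section{The splitting of the whiskers}\label{sec:diff}

\subsection{Estimates for the harmonics of the splitting function}

Put
\[
E(k)=e^{-(\rho-2\delta)|k|-(a-\delta)|k\cdot\nu|}.
\]
Then $E(k)\le e^{-(1-\gamma\delta)N(k)}$ with $\gamma=\max(2/\rho,1/a)$. We take
$\delta_0$ so small that $\gamma\delta\le1/2$. The following lemma is the version
with several frequencies of \cite[Lemma 5.2]{GPSV}; see also \cite{DGJS97,Sau01}.

\begin{lem}\label{lem:fourier}
Let $\Phi$ be holomorphic and bounded on $D$, with $\cL\Phi=0$. Then the Fourier
coefficients of $\Phi(0,\cdot)$ satisfy $|\Phi_k|\le E(k)\sup_D|\Phi|$.
\end{lem}

\begin{proof}
Since $\cL\Phi=0$, the $k$-th coefficient of $\Phi(s,\cdot)$ is
$\Phi_ke^{-i(k\cdot\nu)s}$. Its modulus is at most $e^{-(\rho-2\delta)|k|}\sup_D|\Phi|$.
Now let $\Im s$ tend to $\pm(a-\delta)$, with the sign of $k\cdot\nu$.
\end{proof}

Let $C^{(1)}$ be the integral of $F_P(0)$ along the characteristics. Then
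$\cL C^{(1)}=0$ and $C^{(1)}(0,\theta)=-\mu\nabla M(\theta)$. The difference
$C-C^{(1)}$ is the integral of $F_P(\xi)-F_P(0)$. By Lemma \ref{lem:F} and
\eqref{eq:xi}, it is $O(\mu^2\delta^{-2d-16})$ on $D$. We apply Lemma
\ref{lem:fourier} to this difference and differentiate the Fourier series of $c$ at
$\theta=0$. The result is
\begin{equation}\label{eq:Dc}
Dc(0)=\mu\sum_{k\ne0}(M_kk+r_k)\,k^T,\qquad r_k\in\mathbb C^d,\qquad
|r_k|\lesssim|\mu|\delta^{-2d-16}E(k).
\end{equation}
Since $\ell\ge2d+16$, we have in particular $|r_k|\lesssim E(k)$.

Next, $M_k=f_k\int_\R g(x_h(s))e^{i(k\cdot\nu)s}ds$. Moving the path of integration
to $\Im s=\pm(a-\delta)$ and using \eqref{eq:f} and \eqref{eq:g}, we get
\begin{equation}\label{eq:Mup}
|M_k|\lesssim\delta^{-3}E(k).
\end{equation}

\subsection{The determinant of the splitting matrix}

For an absolutely convergent series of rank one matrices, the Cauchy--Binet formula
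reads
\begin{equation}\label{eq:CB}
\det\sum_kb_kk^T=\frac1{d!}\sum_{k^1,\dots,k^d}
\det(b_{k^1},\dots,b_{k^d})\,\det(k^1,\dots,k^d).
\end{equation}
Only linearly independent tuples contribute, whatever the vectors $b_k$ are. This
is what prevents the error in the largest harmonic from hiding the small
eigenvalues of $Dc(0)$.

\begin{proof}[Proof of Theorem \ref{thm:det}\,\textup{(ii)}]
Apply \eqref{eq:CB} with $b_k=M_kk+r_k$ and with $b_k=M_kk$, and subtract. For an
independent tuple, put $n=\sum_jN(k^j)$. Then $N_*\le n$ and $|k^j|\le n/\rho$, so
$|\det(k^1,\dots,k^d)|\lesssim n^d$.

Expand the difference of the first determinants by multilinearity. Each term
contains at least one column $r_{k^j}$. Each of the other $d-1$ columns is
$O(\delta^{-3}nE(k^j))$, by \eqref{eq:Dc} and \eqref{eq:Mup}. So the tuple contributes
at most a constant times
\[
|\mu|\,\delta^{-2d-16}\,\delta^{-3(d-1)}\,n^{2d-1}\,e^{-(1-\gamma\delta)n}.
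\]
The number of tuples with $N_*+j\le n<N_*+j+1$ is $O((1+N_*+j)^{d^2})$. We sum over
$j\ge0$, using $1-\gamma\delta\ge1/2$, and obtain
\[
\big|\mu^{-d}\det Dc(0)-\det\cM\big|\lesssim
|\mu|\,\delta^{-5d-13}\,(1+N_*)^{d^2+2d-1}\,e^{\gamma\delta N_*}e^{-N_*}.
\]
Now $1+N_*\lesssim\langle\nu\rangle=\delta_0/\delta$, so $e^{\gamma\delta N_*}\lesssim1$.
Also $(5d+13)+(d^2+2d-1)=\ell$. Hence the right hand side is
$O(|\mu|\langle\nu\rangle^\ell e^{-N_*})$. Since $\det\cM\gtrsim e^{-N_*}$ by
Proposition \ref{prop:mel}, item (ii) follows.
\end{proof}

\subsection{Transversality}

\begin{proof}[Proof of Theorem \ref{thm:det}\,\textup{(iii)}]
We work on the real characteristic $(s,\nu s)$, which carries the homoclinic orbit.
Let $v=(v_z,v_\theta,v_J)$, with $v_z=(v_q,v_y)$, be a solution of the variational
equation tangent to both whiskers. It satisfies \eqref{eq:tangent} at both ends.

The velocity of the orbit is one such solution, and its first component is
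$\zeta_1+\cL z$. On this characteristic $\cL z=Bz+F_z(\xi)$ is uniformly small, by
Lemma \ref{lem:F} and \eqref{eq:xi}. Hence
$\int\psi\,(\zeta_1+\cL z)\wedge\zeta_2$ is close to $1$. After subtracting a multiple
of the velocity from $v$, we may assume that $\int\psi\,v_z\wedge\zeta_2=0$. We must
show that $v=0$.

Let $b=\int\psi\,v_\theta$ and $\eta=(v_z,v_\theta-b,v_J)$. Then $\|\eta\|<\infty$, and
$\eta$ satisfies \eqref{eq:norm} and \eqref{eq:lin}, with zero multipliers and
\[
\Gamma=DF(\xi)\eta+\partial_\theta F(\xi)\,b .
\]
Here $\partial_\theta F$ denotes the derivative with respect to the explicit argument
$\theta$. Thus
\begin{equation}\label{eq:eta}
\eta=\cG\big(DF(\xi)\eta+\partial_\theta F(\xi)\,b\big).
\end{equation}

On the other hand, let $\eta'=\partial_\theta\xi\;b$, restricted to the same
characteristic. Its norm is finite by Cauchy's estimate. Differentiating
\eqref{eq:red} and \eqref{eq:norm}, we see that $\eta'$ also solves \eqref{eq:eta},
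with multipliers $Dc_0(0)b$ and $Dc(0)b$.

The bound $\|\cG\,DF(\xi)\|\le1/2$ holds on a single characteristic too, so
$\eta=\eta'$. By the uniqueness in Lemma \ref{lem:G} the multipliers agree, that is,
$Dc(0)b=0$. Hence $b=0$, $\eta=\eta'=0$ and $v=0$.
\end{proof}

\section{Computation of the Melnikov potential}\label{sec:mel}

It remains to prove Proposition \ref{prop:mel}. By \eqref{eq:M},
\[
M_k=f_k\,\hat g(k\cdot\nu),\qquad \hat g(\lambda)=\int_\R g(x_h(s))e^{i\lambda s}\,ds .
\]
We claim that $\hat g(\lambda)\gtrsim e^{-a|\lambda|}$ for all real $\lambda$.

In case (A), $g(x_h)=2\sech^2s$. Since $\sinh x\le xe^x$ for $x\ge0$,
\[
\hat g(\lambda)=\frac{2\pi\lambda}{\sinh(\pi\lambda/2)}\ge4e^{-\pi|\lambda|/2}.
\]

In case (B), formula \eqref{eq:hom} gives
\[
g(x_h)=2^{2m-1}\sech^{2m-2}s\;\sech2s .
\]
The Fourier transform of $\sech s$ is $\pi\sech(\pi\lambda/2)$, which is positive. So
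the transform of $\sech^{2m-2}s$, being a repeated convolution, is a positive
integrable function $\varrho$. The transform of $\sech2s$ is
$\frac\pi2\sech(\pi\lambda/4)\ge\frac\pi2e^{-\pi|\lambda|/4}$. Therefore
\[
\hat g(\lambda)\ge2^{2m-3}\int_\R\varrho(\lambda')e^{-\pi|\lambda-\lambda'|/4}\,d\lambda'
\ge2^{2m-3}e^{-\pi|\lambda|/4}\int_\R\varrho(\lambda')e^{-\pi|\lambda'|/4}\,d\lambda' .
\]

This proves the claim. Together with \eqref{eq:f}, it gives $M_k\gtrsim e^{-N(k)}$ for
$k\ne0$. Finally, by \eqref{eq:CB},
\[
\det\cM=\frac1{d!}\sum_{k^1,\dots,k^d}M_{k^1}\cdots M_{k^d}\,\det(k^1,\dots,k^d)^2 .
\]
All the terms are nonnegative. For a tuple which attains $N_*$, the determinant is a
nonzero integer, so the corresponding term is $\gtrsim e^{-N_*}$. This completes the
proof of Proposition \ref{prop:mel}.

\begin{thebibliography}{DGJS97}

\bibitem[Arn64]{Arn64} V.~I. Arnold, \emph{Instability of dynamical systems with
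several degrees of freedom}, Soviet Math. Dokl. \textbf{5} (1964), 581--585.

\bibitem[BB02]{BB02} M. Berti and P. Bolle, \emph{A functional analysis approach to
Arnold diffusion}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{19} (2002),
395--450.

\bibitem[Bes96]{Bes96} U. Bessi, \emph{An approach to Arnold's diffusion through the
calculus of variations}, Nonlinear Anal. \textbf{26} (1996), 1115--1135.

\bibitem[BKZ16]{BKZ16} P. Bernard, V. Kaloshin and K. Zhang, \emph{Arnold diffusion in
arbitrary degrees of freedom and normally hyperbolic invariant cylinders}, Acta Math.
\textbf{217} (2016), 1--79.

\bibitem[CL22]{CL22} Q. Chen and R. de la Llave, \emph{Analytic genericity of diffusing
orbits in a priori unstable Hamiltonian systems}, Nonlinearity \textbf{35} (2022).

\bibitem[DG04]{DG04} A. Delshams and P. Guti\'errez, \emph{Exponentially small splitting
for whiskered tori in Hamiltonian systems: continuation of transverse homoclinic
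orbits}, Discrete Contin. Dyn. Syst. \textbf{11} (2004), 757--783.

\bibitem[DGG16]{DGG16} A. Delshams, M. Gonchenko and P. Guti\'errez, \emph{Exponentially
small splitting of separatrices and transversality associated to whiskered tori with
quadratic frequency ratio}, SIAM J. Appl. Dyn. Syst. \textbf{15} (2016), 981--1024.

\bibitem[DGJS97]{DGJS97} A. Delshams, V. Gelfreich, \`A. Jorba and T.~M. Seara,
\emph{Exponentially small splitting of separatrices under fast quasiperiodic forcing},
Comm. Math. Phys. \textbf{189} (1997), 35--71.

\bibitem[Fen77]{Fen77} N. Fenichel, \emph{Asymptotic stability with rate conditions II},
Indiana Univ. Math. J. \textbf{26} (1977), 81--93.

\bibitem[FM00]{FM00} E. Fontich and P. Mart\'in, \emph{Differentiable invariant manifolds
for partially hyperbolic tori and a lambda lemma}, Nonlinearity \textbf{13} (2000),
1561--1593.

\bibitem[GGM00]{GGM00} G. Gallavotti, G. Gentile and V. Mastropietro,
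\emph{Hamilton--Jacobi equation, heteroclinic chains and Arnol'd diffusion in three time
scale systems}, Nonlinearity \textbf{13} (2000), 323--340.

\bibitem[GPSV20]{GPSV} M. Guardia, J. Paradela, T.~M. Seara and C. Vidal, \emph{Symbolic
dynamics in the restricted elliptic isosceles three body problem}, arXiv:2012.04696.

\bibitem[HPS77]{HPS77} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds},
Lecture Notes in Math. 583, Springer, 1977.

\bibitem[KZ20]{KZ20} V. Kaloshin and K. Zhang, \emph{Arnold diffusion for smooth systems
of two and a half degrees of freedom}, Ann. of Math. Stud. 208, Princeton University
Press, 2020.

\bibitem[LM05]{LM05} P. Lochak and J.-P. Marco, \emph{Diffusion times and stability
exponents for nearly integrable analytic systems}, Cent. Eur. J. Math. \textbf{3} (2005),
342--397.

\bibitem[LMS03]{LMS03} P. Lochak, J.-P. Marco and D. Sauzin, \emph{On the splitting of
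invariant manifolds in multidimensional near-integrable Hamiltonian systems}, Mem. Amer.
Math. Soc. \textbf{163} (2003), no.~775.

\bibitem[Loc99]{Loc99} P. Lochak, \emph{Arnold diffusion; a compendium of remarks and
questions}, in Hamiltonian systems with three or more degrees of freedom, Kluwer, 1999,
168--183.

\bibitem[Sau01]{Sau01} D. Sauzin, \emph{A new method for measuring the splitting of
invariant manifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 159--221.

\bibitem[SV01]{SV01} C. Sim\'o and C. Valls, \emph{A formal approximation of the
splitting of separatrices in the classical Arnold's example of diffusion with two equal
parameters}, Nonlinearity \textbf{14} (2001), 1707--1760.

\bibitem[Zha11]{Zha11} K. Zhang, \emph{Speed of Arnold diffusion for analytic Hamiltonian
systems}, Invent. Math. \textbf{186} (2011), 255--290.

\end{thebibliography}

\end{document}
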